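\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{UNIQUENESS OF THE CONSTANT MEAN CURVATURE FOLIATION OF AN ASYMPTOTICALLY FLAT END WITHOUT STABILITY}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\maketitle

\begin{abstract}
We prove that an asymptotically flat end of nonzero mass, of any dimension $n\ge3$ and any decay rate $q>(n-2)/2$, has exactly one foliation near infinity by closed hypersurfaces of constant mean curvature. Nothing is assumed about the stability, topology, curvature or position of the leaves. This answers a question of Ye. Under a mild further condition on the scalar curvature, we describe all embedded constant mean curvature hypersurfaces that enclose a large ball: each one is a leaf, or is close to a cluster of $N\ge2$ equal spheres, one of which is centered. Every $N$ occurs.
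\end{abstract}

\section{Introduction}

Let $n\ge3$ and let $\omega$ be the area of the unit sphere $S^{n-1}$. We write $B_r(p)$ for Euclidean balls and $B_r=B_r(0)$. The notation $f=O_k(|x|^{-q})$ stands for $\partial^lf=O(|x|^{-q-l})$, $0\le l\le k$.

\begin{definition}\label{af}
An \emph{asymptotically flat end} is the complement of a ball in $\R^n$, with a smooth metric $g_{ij}=\delta_{ij}+h_{ij}$ such that
\[
h=O_2(|x|^{-q})\quad\text{for some }q>\frac{n-2}2,
\]
and such that the scalar curvature $R$ is integrable and is $o(|x|^{-n})$. Its mass is
\[
m=\frac1{2(n-1)\omega}\lim_{r\to\infty}\int_{|x|=r}(h_{ij,j}-h_{jj,i})\frac{x^i}{r}\,d\mu_e .
\]
Here and below the subscript $e$ refers to the Euclidean metric.
\end{definition}

\begin{definition}
A \emph{CMC hypersurface} is a closed, connected, embedded hypersurface $\Sigma$ in the end whose mean curvature $H$ (the sum of the principal curvatures for the outward normal $\nu$) is constant. It bounds a bounded domain $\Omega\subset\R^n$, and it \emph{encloses} $B_r$ if $\overline{B_r}\subset\Omega$. A \emph{CMC foliation} is a $C^2$ foliation by CMC hypersurfaces of an open subset of the end that contains a neighborhood of infinity.
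\end{definition}

We call $\Sigma$ \emph{stable} if $\int_\Sigma|\nabla f|^2\ge\int_\Sigma(|A|^2+\Ric(\nu,\nu))f^2$ whenever $\int_\Sigma f=0$, where $A$ is the second fundamental form. We call it \emph{outward minimizing} if $|\Sigma|\le|\partial\Omega'|$ for every bounded domain $\Omega'\supset\Omega$ with piecewise smooth boundary. Set
\[
r_0=\min_\Sigma|x|,\qquad r_1=\max_\Sigma|x|,\qquad \lambda=\frac{n-1}{H}.
\]
If $\Sigma$ encloses a large ball, then $H>0$; see (\ref{radii}).

CMC foliations were constructed by Huisken and Yau \cite{HY} and Ye \cite{Ye} in asymptotically Schwarzschild ends, and by Huang \cite{H} and Nerz \cite{N} in more general three-dimensional ends. The uniqueness theorems in \cite{HY,H,N} bound $r_1$ in terms of $r_0$. Qing and Tian \cite{QT} removed this bound for stable spheres in the Schwarzschild case. For general asymptotics Ma proved the following.

\begin{theorem}[\cite{Ma1}]\label{ma}
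Consider a three-dimensional initial data set with $m>0$ that satisfies the Regge--Teitelboim condition. Suppose $h=h^1(\theta)/|x|+O_5(|x|^{-2})$, where $h^1\in C^5(S^2)$ is close enough to $\delta$ in $W^{k,2}(S^2)$, $k>2$. Then a foliation by stable CMC spheres that enclose a large compact set and satisfy $\log r_1=o(r_0^{1/4})$ is the foliation of \cite{H}.
\end{theorem}

Later Ma \cite{Ma2} proved uniqueness of stable enclosing spheres with no radius condition when $n=3$ and $h=O_4(|x|^{-1})$. For slower decay, Eichmair and Koerber obtained this result.

\begin{theorem}[\cite{EK}]
Suppose the end belongs to a complete manifold, $h=O_3(|x|^{-q})$ and $m\ne0$. Then it has a CMC foliation by spheres, which are stable if and only if $m>0$. If $n=3$, $R\ge0$ and $m>0$, every stable CMC sphere that encloses a sufficiently large ball is a leaf.
\end{theorem}

For $m>0$, large isoperimetric regions are also bounded by leaves; see \cite{CESY} for $n=3$, $R\ge0$, and \cite{Yu} for $n\ge4$.

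Less is known without stability. Brendle \cite{Br} proved an Alexandrov theorem in the exact Schwarzschild metric of positive mass. On the other hand, Ma \cite{Ma3} found unstable enclosing CMC spheres, made of three bubbles, in an asymptotically Schwarzschild end. For foliations of asymptotically Schwarzschild ends, Ye \cite{Ye} proved uniqueness under two conditions: the leaves are ``weakly balanced'' about a fixed point, and $|A|\operatorname{diam}\Sigma$ is bounded. He left open whether uniqueness holds with no condition. Our main result shows that it does, in every asymptotically flat end of nonzero mass.

\begin{theorem}\label{main}
An asymptotically flat end with $m\ne0$ has a CMC foliation $\{\Sigma_\lambda\}_{\lambda>\lambda_0}$ by spheres with $H=(n-1)/\lambda$ and $\lambda^{-1}\Sigma_\lambda\to S^{n-1}$. Every CMC foliation of the end coincides with it outside a compact set.
\end{theorem}

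\begin{remark}
Theorem \ref{main} removes from Theorem \ref{ma} the stability and the topology of the leaves, the radius condition, the Regge--Teitelboim condition, the special form of $h$, the sign of the mass, and the restrictions $n=3$ and $q=1$. The existence statement is known for $n=3$ \cite{N} and for $h=O_3(|x|^{-q})$ \cite{EK}.
\end{remark}

\begin{remark}
The remaining hypotheses are needed. Euclidean space shows this for $m\ne0$. It also shows that $q=(n-2)/2$ cannot be allowed: as in \cite{DS}, the pullback of the flat metric by $x\mapsto(1+|x|^{-q})x$ then has $m=q^2/2$. Example \ref{ex2} shows that $R=o(|x|^{-n})$ cannot be weakened to $R=O(|x|^{-n})$, even when $R\ge0$.
\end{remark}

For a single hypersurface, the bubbling found in \cite{Ma3} turns out to be the only way in which uniqueness can fail.

\begin{theorem}\label{structure}
Suppose $m\neq0$ and that
\begin{equation}\label{extra}
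|x||\nabla R|\ \text{ or }\ |x||R|\ \text{ is integrable near infinity.}
\end{equation}
For every $\varepsilon>0$ there is $r$ with the following property. If a CMC hypersurface $\Sigma$ encloses $B_r$, then $|r_0/\lambda-1|\le\varepsilon$, and there are points $c_1=0,c_2,\dots,c_N$ such that
\begin{itemize}
\item $|c_j-c_k|\ge(2-\varepsilon)\lambda$ for $j\ne k$;
\item $\Sigma$ is within Hausdorff distance $\varepsilon\lambda$ of $\bigcup_j\partial B_\lambda(c_j)$;
\item $(1-\varepsilon)N\le|\Sigma|/(\omega\lambda^{n-1})\le(1+\varepsilon)N$;
\item either $N\ge2$ or $\Sigma=\Sigma_\lambda$.
\end{itemize}
\end{theorem}

No bound on area or diameter is assumed, and $r$ does not depend on $N$. Condition (\ref{extra}) holds in scalar flat ends and in the setting of Theorem \ref{ma}. We do not know whether it can be dropped from Theorem \ref{structure}. It is not needed for Theorem \ref{main}, nor for the following criteria.

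\begin{theorem}\label{criteria}
Suppose $m\ne0$ and $\varepsilon>0$. There is $r$ such that a CMC hypersurface $\Sigma$ enclosing $B_r$ equals $\Sigma_\lambda$ as soon as one of the following holds:
\begin{itemize}
\item[(a)] $|\Sigma|\le(2-\varepsilon)\,\omega\lambda^{n-1}$;
\item[(b)] $\Sigma$ is outward minimizing;
\item[(c)] $\Sigma$ is stable.
\end{itemize}
\end{theorem}

In Example \ref{ex1} every $N$ occurs, in every dimension and for either sign of $m$. So the constant $2$ in (a) is optimal.

Without stability no curvature estimate is available for $\Sigma$, so we work in $\Omega$. We use the torsion function, as in Reilly's proof of Alexandrov's theorem \cite{Re}, together with Weinberger's $P$-function \cite{We}. In Euclidean space the quantity $D$ below appears in the work of Magnanini and Poggesi \cite{MP}, and Ciraolo and Maggi \cite{CM} used the torsion function to detect tangent balls. That the first variation along translations sees the mass is the idea behind \cite{HY,QT,Ma1,EK}. The new step is to estimate that first variation through $D$, with constants that are independent of the area of $\Sigma$ and of $\lambda/r_0$.

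Section 2 contains the integral estimates. In Section 3 we use them to bound $D$ and to locate the origin. Section 4 identifies the blow-down limits, and Section 5 treats hypersurfaces that are close to a centered sphere. The examples are in Section 6, and the theorems are proved in Section 7.

\section{Integral estimates}

From now on $m\neq0$. Decreasing $q$ if necessary, we assume $q<n-2$. In Sections 2--4, $\Sigma$ is a CMC hypersurface that encloses the origin, and $r_0$ is large. Constants $C,c>0$ depend only on the end, and $o(1)$ tends to zero as $r_0\to\infty$, uniformly in $\Sigma$. Comparing $\Sigma$ with $\partial B_{r_0}$ and $\partial B_{r_1}$ at the points of contact, we find $H>0$ and
\begin{equation}\label{radii}
(1-o(1))\,r_0\le\lambda\le(1+o(1))\,r_1 .
\end{equation}

In these three sections we replace $h$ by $\chi(|x|/r_0)h$, where $\chi$ is a fixed cutoff equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,\infty)$. This gives a metric on $\R^n$, still called $g$, which is unchanged outside $B=B_{r_0/2}$. Put
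\[
\rho=(r_0^2+|x|^2)^{1/2},\qquad\eta=r_0^{\frac{n-2}2-q}=o(1),\qquad 2^*=\frac{2n}{n-2}.
\]
Then $|\partial^kh|\le C\rho^{-q-k}$ for $k\le2$, and
\begin{equation}\label{weights}
r_0^{-q}+\|\rho^{-1-q}\|_{L^2(\R^n)}+\|\rho^{-2-q}\|_{L^{2n/(n+2)}(\R^n)}\le C\eta .
\end{equation}

Let $u$ solve
\[
\Delta u=n/\lambda\ \text{ in }\Omega,\qquad u=0\ \text{ on }\Sigma,
\]
and define
\[
Y=\nabla u,\qquad S=\nabla Y-\lambda^{-1}I,\qquad w=\big(|Y|^2-2u/\lambda\big)^{1/2}.
\]
The tensor $S$ is symmetric and trace free. By the maximum principle and Hopf's lemma, $u<0$ in $\Omega$, and $w$ is smooth and positive on $\overline\Omega$. We have $w\nabla w=SY$, and hence
\begin{equation}\label{basic}
|Y|\le w,\qquad|\nabla w|\le|S|,\qquad\tfrac12\Delta w^2=|S|^2+\Ric(Y,Y),
\end{equation}
the last by Bochner's formula. On $\Sigma$ we have $\Delta u=\nabla^2u(\nu,\nu)+H\partial_\nu u$, so
\begin{equation}\label{bdry}
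Y=w\nu,\qquad S(\nu,\nu)=H(1-w),\qquad\partial_\nu w^2=2Hw(1-w).
\end{equation}

We know nothing yet about the shape of $\Omega$. The field $Y$ nevertheless gives uniform functional inequalities.

\begin{lemma}
Let $M=\max w$. Every Lipschitz function $f$ on $\overline\Omega$ satisfies
\begin{equation}\label{poincare}
\frac1{M^2\lambda^2}\int_\Omega f^2\le\int_\Omega|\nabla f|^2+\frac1{M\lambda}\int_\Sigma f^2 .
\end{equation}
If $f\ge0$ and $f$ vanishes on $\Sigma\cap\{w<M/4\}$, then also
\begin{align}
\int_\Sigma f&\le C\int_\Omega\Big(|\nabla f|+\frac f{M\lambda}\Big),\label{trace}\\
\|f\|^2_{L^{2^*}(\Omega)}&\le C\Big(\int_\Omega|\nabla f|^2+\frac1{M\lambda}\int_\Sigma f^2\Big).\label{sobolev}
\end{align}
\end{lemma}

\begin{proof}
The divergence theorem gives
\begin{equation}\label{divY}
\int_\Sigma\phi w=\int_\Omega\Big(\langle\nabla\phi,Y\rangle+\frac n\lambda\phi\Big).
\end{equation}
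Taking $\phi=f^2$ and using $2M|f||\nabla f|\le f^2/\lambda+M^2\lambda|\nabla f|^2$, we get (\ref{poincare}). Taking $\phi=f$, we get (\ref{trace}).

Now let $\phi=f^{2(n-1)/(n-2)}$, extended by zero. The Sobolev inequality in $BV(\R^n)$, and (\ref{trace}) applied to $\phi$, give
\[
\|\phi\|_{L^{n/(n-1)}}\le C\Big(\int_\Omega|\nabla\phi|+\int_\Sigma\phi\Big)\le C\int_\Omega\Big(|\nabla\phi|+\frac{\phi}{M\lambda}\Big).
\]
By the Cauchy--Schwarz inequality, $\|f\|_{L^{2^*}}\le C(\|\nabla f\|_{L^2}+\|f\|_{L^2}/(M\lambda))$. With (\ref{poincare}) this is (\ref{sobolev}).
\end{proof}

\begin{lemma}\label{gradient}
For large $r_0$ we have $w\le4$, $|u|\le8\lambda$ and $|u|\le C\rho$.
\end{lemma}

\begin{proof}
Suppose $M>4$. For $k\ge M^2/4$ let $f=(w^2-k)_+$. At points of $\Sigma$ where $f>0$ we have $w>2$, so (\ref{bdry}) gives $\partial_\nu w^2\le-Hf$. By (\ref{basic}), $\Delta w^2\ge-CM^2\rho^{-2-q}$. Multiplying by $f$ and integrating,
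\[
\int_\Omega|\nabla f|^2+H\int_\Sigma f^2\le CM^2\int_\Omega\rho^{-2-q}f .
\]
Thus (\ref{sobolev}) and H\"older's inequality give
\[
\|f\|_{L^{2^*}}\le CM^2\|\rho^{-2-q}\|_{L^{2n/(n+2)}(\{w^2>k\})}.
\]
Let $a(k)$ be the volume of $\{w^2>k\}$. The choice $k=M^2/4$ and (\ref{weights}) show that $a(M^2/2)\le C$. Since $\rho\ge r_0$, we also get
\[
a(l)\le\Big(\frac{CM^2r_0^{-2-q}}{l-k}\Big)^{2^*}a(k)^{\frac{n+2}{n-2}}\qquad\text{for }l>k\ge M^2/2 .
\]
Stampacchia's iteration lemma \cite[Chapter II, Lemma B.1]{KS} now gives $a(k)=0$ for $k=M^2/2+CM^2r_0^{-2-q}$. For large $r_0$ this contradicts $\max w^2=M^2$.

So $w\le4$, and $-2u/\lambda\le w^2\le16$. Finally $u$, extended by zero, is uniformly Lipschitz and vanishes at a point with $|x|=r_0$.
\end{proof}

For a field of endomorphisms $F$ on $\overline\Omega$, put $\tr_\Sigma F=\tr F-\langle F\nu,\nu\rangle$ and
\[
T(F)=\int_\Sigma(1-w)\tr_\Sigma F-\int_\Omega\tr(SF).
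\]
We measure the deviation of $\Omega$ from a union of balls by
\[
D=\int_\Omega|S|^2+H\int_\Sigma(1-w)^2,\qquad\E=|S|+\frac{|1-w|}\lambda .
\]
By (\ref{bdry}), and by (\ref{poincare}) with $f=1-w$,
\begin{equation}\label{TS}
T(S)=-D,\qquad\int_\Omega\E^2\le CD .
\end{equation}
We shall use the pointwise identity
\begin{equation}\label{ibp}
\dv\big((\tr F)V-FV\big)=\beta_F(V)+\tr F\,\dv V-\tr(F\nabla V),
\end{equation}
where $V$ is a vector field and $\beta_F$ is the one-form $\nabla_jF^i_i-\nabla_iF^i_j$. The Ricci identity says that $\beta_{\nabla X}=-\Ric(X,\cdot)$ for every vector field $X$.

\begin{lemma}\label{variation}
Let $G=\Ric-\frac12Rg$. Every smooth vector field $X$ on $\overline\Omega$ satisfies
\[
T(\nabla X)=\int_\Omega\Ric(X,Y)=\frac12\int_\Omega R\langle X,Y\rangle-\int_\Omega u\langle G,\nabla X\rangle .
\]
\end{lemma}

\begin{proof}
Integrating (\ref{ibp}) with $F=\nabla X$ and $V=Y$, we obtain
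\[
\int_\Sigma w\dv_\Sigma X=\int_\Omega\big(H\dv X-\tr(S\nabla X)-\Ric(X,Y)\big).
\]
Subtract this from the first variation formula $\int_\Sigma\dv_\Sigma X=H\int_\Omega\dv X$. This proves the first equality. The second follows from $\dv G=0$ and $u|_\Sigma=0$.
\end{proof}

Near the origin the weight $H$ in the definition of $D$ is too small for our purposes. The next lemma improves it.

\begin{lemma}\label{weighted}
We have
\[
\int_\Sigma|1-w|\rho^{-1-q}+\int_\Omega|1-w|\rho^{-2-q}\le C\eta(1+D^{1/2}).
\]
In particular, $|T(F)|\le C\eta(1+D^{1/2})$ if $|F|\le C\rho^{-1-q}$.
\end{lemma}

\begin{proof}
Let $f=(w-1)_+$. Either $f=0$ or $1<M\le4$. So (\ref{sobolev}) gives $\|f\|_{L^{2^*}}\le CD^{1/2}$. Applying (\ref{trace}) to $f\rho^{-1-q}$, and using (\ref{weights}) and (\ref{TS}),
\[
\int_\Sigma(w-1)_+\rho^{-1-q}\le C\int_\Omega\big(\E\rho^{-1-q}+f\rho^{-2-q}\big)\le C\eta D^{1/2}.
\]
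For the other sign take $X=\rho^{-1-q}x$, where $x$ is the position field. Since $q<n-2$,
\[
\dv_\Sigma X\ge(n-2-q-o(1))\rho^{-1-q}\ge c\rho^{-1-q}.
\]
Also $|\nabla X|\le C\rho^{-1-q}$ and $|\Ric(X,Y)|\le C\rho^{-2-2q}$. Therefore Lemma \ref{variation} gives
\[
c\int_\Sigma(1-w)_+\rho^{-1-q}\le C\int_\Sigma(w-1)_+\rho^{-1-q}+C\eta D^{1/2}+C\eta^2 .
\]
This bounds the integral over $\Sigma$. Finally $\dv(\rho^{-2-q}x)\ge c\rho^{-2-q}$, so the divergence theorem for $|1-w|\rho^{-2-q}x$ gives
\[
c\int_\Omega|1-w|\rho^{-2-q}\le C\int_\Omega|S|\rho^{-1-q}+C\int_\Sigma|1-w|\rho^{-1-q}.\qedhere
\]
\end{proof}

The covariant derivative of the position field differs from $I$ by a term of size $\rho^{-q}$. For such a term the Cauchy--Schwarz inequality would lose a factor depending on the size of $\Omega$. We avoid the loss by using the first variation a second time.

\begin{lemma}\label{second}
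If $E$ is smooth with $|E|\le C\rho^{-q}$ and $|\nabla E|\le C\rho^{-1-q}$, then
\[
\lambda^{-1}|T(E)|\le C\eta(1+D).
\]
\end{lemma}

\begin{proof}
Put $b=\rho^{-q}|S|+\rho^{-1-q}$. By (\ref{weights}) and (\ref{TS}),
\[
\int_\Omega\big(b\,\E+\rho^{-2-2q}\big)\le C\eta(1+D).
\]
Let $Z=wEY$ and write $\nabla Z=\lambda^{-1}wE+F$. By (\ref{basic}) and Lemma \ref{gradient},
\[
|F|\le Cwb,\qquad|\beta_F|\le|\Ric||Z|+\lambda^{-1}|\beta_{wE}|\le C\big(\rho^{-2-2q}+b/\lambda\big).
\]
We estimate the three terms of
\[
\lambda^{-1}T(E)=T(\nabla Z)+\lambda^{-1}T\big((1-w)E\big)-T(F).
\]
The first is $O(\eta^2)$ by Lemma \ref{variation}. The second is $O(r_0^{-q}D)$ by the definition of $T$ and (\ref{TS}). In the third, the integral over $\Omega$ is at most $C\int_\Omega b\,\E$ in absolute value.

For the remaining integral over $\Sigma$, let $V=(1-w)Y/w$. Then $V=(1-w)\nu$ on $\Sigma$, and (\ref{basic}) gives $|V|\le|1-w|$ and $w|\nabla V|\le C\E$. Integrating (\ref{ibp}), we conclude that
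\begin{align*}
\Big|\int_\Sigma(1-w)\tr_\Sigma F\Big|&\le C\int_\Omega\big(|\beta_F||1-w|+|F||\nabla V|\big)\\
&\le C\int_\Omega\big(\rho^{-2-2q}+b\,\E\big).\qedhere
\end{align*}
\end{proof}

\section{The mass and the position of the origin}

Let $\kappa=2(n-1)\omega$ and $\dot R=h_{ij,ij}-h_{jj,ii}$. For an affine function $\ell$ define
\begin{equation}\label{flux}
\Xi(\ell)^i=\ell\,(h_{ij,j}-h_{jj,i})-h_{ij}\partial_j\ell+h_{jj}\partial_i\ell,\qquad\text{so that}\qquad\dv_e\Xi(\ell)=\ell\dot R .
\end{equation}
For the original metric $R-\dot R=O(|x|^{-2-2q})$, so $\dot R$ is integrable and is $o(|x|^{-n})$. Hence the flux of $\Xi(1)$ through $\partial B$ is $\kappa m+o(1)$, and the flux of $\Xi(x^k)$ is $o(r_0)$. The cutoff does not change these fluxes. For the modified metric we therefore have
\begin{equation}\label{core}
\int_BR=\kappa m+o(1),\qquad\int_BR\,x^k=o(r_0),\qquad\int_{\R^n\setminus B}|R|=o(1).
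\end{equation}

Let $y\in\R^n$ be the Euclidean mean value of $Y$ over $B$. It is bounded. If $\Omega$ were a Euclidean ball, $-\lambda y$ would be its center. Write
\[
Y=y+x/\lambda+\zeta\quad\text{on }B .
\]
Then $\zeta$ is bounded, has mean zero, and satisfies $|\partial\zeta|\le C(|S|+\rho^{-1-q})$. The Poincar\'e inequality and the bound $\|R\|_{L^2(B)}\le C\eta/r_0$ give
\begin{equation}\label{zeta}
\|\zeta\|_{L^2(B)}\le Cr_0(1+D^{1/2}),\qquad\int_B|R|\big(|\zeta|+r_0^{-q}\big)\le C\eta(1+D^{1/2}).
\end{equation}

\begin{proposition}\label{key}
We have
\[
|y|\le o(1)(1+D^{1/2})\qquad\text{and}\qquad D\le o(1)\,r_1/\lambda .
\]
If (\ref{extra}) holds, then $D=o(1)$.
\end{proposition}

\begin{proof}
First apply Lemma \ref{variation} to $X=\partial/\partial x^k$. Here $|\nabla X|\le C\rho^{-1-q}$. So $T(\nabla X)$ is estimated by Lemma \ref{weighted}, and $\int_\Omega|u||G||\nabla X|\le C\eta^2$ because $|u|\le C\rho$. By (\ref{radii}), (\ref{core}) and (\ref{zeta}),
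\[
\int_\Omega R\langle X,Y\rangle=\kappa m\,y^k+o(1)(1+D^{1/2}).
\]
Since $m\ne0$, this proves the estimate for $y$.

Next apply the lemma to $X=Y-x/\lambda$. We have $\nabla X=S-E/\lambda$, where $E^i_j=\Gamma^i_{jk}x^k$ satisfies the hypotheses of Lemma \ref{second}. With (\ref{TS}) this gives
\[
T(\nabla X)=-D+o(1)(1+D).
\]
From $|u|\le C\min\{\rho,\lambda\}$ we get $\int_\Omega|u||G||\nabla X|\le C\eta D^{1/2}+C\eta^2$. On $B$,
\[
\langle X,Y\rangle=|y|^2+y\cdot x/\lambda+O(|\zeta|+r_0^{-q}).
\]
Using (\ref{core}) and (\ref{zeta}) again, we arrive at
\[
D+\frac\kappa2m|y|^2=\frac12J+o(1)(1+D),\qquad J=\frac1\lambda\int_{\Omega\setminus B}R\langle x,Y\rangle .
\]
Since $y$ is bounded, the first part of the proof allows us to absorb the term $m|y|^2$. So $D\le|J|+o(1)$.

In general $|J|\le o(1)\,r_1/\lambda$ by (\ref{core}), and $r_1/\lambda\ge1/2$. If $|x||R|$ is integrable, then $J=o(1)$. If $|x||\nabla R|$ is integrable, we integrate by parts, using $Y=\nabla u$, $u|_\Sigma=0$ and $|u|\le8\lambda$:
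\[
|J|\le C\int_{\R^n\setminus B}\big(|R|+|x||\nabla R|\big)+Cr_0\int_{\partial B}|R|=o(1).\qedhere
\]
\end{proof}

\begin{corollary}\label{center}
Along a sequence with $r_0\to\infty$ and $D$ bounded, the mean value over $B$ of
\[
\Big|\frac{2u}\lambda-\Big(\frac{|x|^2}{\lambda^2}-1\Big)\Big|
\]
tends to zero, and $\liminf r_0/\lambda>0$.
\end{corollary}

\begin{proof}
We have $y\to0$. The mean value of $|\zeta|^2$ over $B$ is $O(r_0^{2-n})$ by (\ref{zeta}), and that of $|1-w|$ is $O(\eta r_0^{2+q-n})$ by Lemma \ref{weighted}. The first claim now follows from $2u/\lambda=|Y|^2-w^2$. It implies the second, because $|u|\le Cr_0$ on $B$.
\end{proof}

\section{Blow down analysis}

Let $\Sigma_i$ be a sequence of CMC hypersurfaces that enclose the origin, with $r_0\to\infty$. We pass to subsequences freely and often omit the index. For $K\subset\R^n$ put
\[
\mu(K)=\int_{\Omega\cap K}\E^2+H\int_{\Sigma\cap K}(1-w)^2,
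\]
so that $\mu(\R^n)\le CD$. We call a sequence of points $p_i\in\R^n$ \emph{admissible} if
\[
\lambda_i^{2-n}\mu_i\big(B_{t\lambda_i}(p_i)\big)\to0\qquad\text{for every }t>0 .
\]
If $D$ is bounded, every sequence is admissible.

We blow down by $x\mapsto(x-p_i)/\lambda_i$, and we replace $u_i$ by $u_i/\lambda_i$, extended by zero. Let $o$ be the limit of $-p_i/\lambda_i$, possibly at infinity. The rescaled metrics converge to the Euclidean metric uniformly, and in $C^2_{loc}$ away from $o$. Their Christoffel symbols tend to zero in $L^2$, by (\ref{weights}).

\begin{lemma}\label{limit}
If $p_i$ is admissible, there is a union $U$ of disjoint open unit balls such that, after blowing down:
\begin{itemize}
\item $u_i\to u_\infty$ locally uniformly, where $u_\infty=\frac12(|x-c|^2-1)$ on each ball $B_1(c)$ of $U$, and $u_\infty=0$ elsewhere;
\item $\Omega_i\to U$ in $L^1_{loc}$, and the area measures of $\Sigma_i$ converge to that of $\partial U$;
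\item $\Sigma_i\to\partial U$ locally in Hausdorff distance.
\end{itemize}
If $D$ is bounded and $o$ is finite, then $B_1(o)$ is one of the balls.
\end{lemma}

\begin{proof}
By Lemma \ref{gradient}, $u_i$ converges locally uniformly to some $u_\infty\le0$, and $\nabla u_i\to\nabla u_\infty$ weakly. Let $U=\{u_\infty<0\}$. A compact subset of $U$ lies in $\Omega_i$ for large $i$, and on it $\partial^2u_i\to I$ and $w_i\to1$ in $L^2$. Hence $\partial^2u_\infty=I$ and $|\nabla u_\infty|^2-2u_\infty=1$ on $U$. So $u_\infty=\frac12(|x-c|^2-1)$ on each component of $U$, for some $c$. Since $u_\infty$ vanishes on the boundary of the component, the component is $B_1(c)$.

For $\phi\in C^1_c(\R^n)$, integration by parts and (\ref{divY}) give
\begin{align*}
\int_{\Omega_i}\phi w_i^2&=-\int_{\R^n}u_i\big((n+2)\phi+\langle\nabla\phi,\nabla u_i\rangle\big)\longrightarrow\int_U\phi,\\
\int_{\Sigma_i}\phi w_i&=\int_{\Omega_i}\big(n\phi+\langle\nabla\phi,\nabla u_i\rangle\big)\longrightarrow\int_{\partial U}\phi .
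\end{align*}
The limits are evaluated by the same identities for $u_\infty$ on each ball. Since $w_i\to1$ in $L^2_{loc}(\Omega_i)$, the first line gives $\Omega_i\to U$ in $L^1_{loc}$; this is used in the second line. Since $1\le2w_i+(1-w_i)^2$, the areas of $\Sigma_i$ are locally bounded. As $w_i\to1$ in $L^2_{loc}(\Sigma_i)$, the area measures converge.

Consequently the local Hausdorff limit of $\Sigma_i$ contains $\partial U$. Away from $o$ the monotonicity formula bounds the area ratios of $\Sigma_i$ from below, so the limit lies in $\partial U\cup\{o\}$. It has no isolated point, because $\Sigma_i$ is connected and its rescaled diameter is at least $1/2$ by (\ref{radii}). So it equals $\partial U$.

The last assertion follows from Corollary \ref{center}, which gives $u_\infty=\frac12(|x-o|^2-1)$ near $o$.
\end{proof}

\begin{lemma}\label{smooth}
If $D$ is bounded and, for $p_i=0$, the limit is $U=B_1$, then $\lambda_i^{-1}\Sigma_i$ is a graph over $S^{n-1}$ that tends to $S^{n-1}$ in $C^2$.
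\end{lemma}

\begin{proof}
This is Allard's theorem. Since we control only two derivatives of the metric, we recall the blow-up argument from \cite{Wh}. By connectedness the whole of $\lambda_i^{-1}\Sigma_i$ converges to $S^{n-1}$, and near $S^{n-1}$ the metrics converge in $C^2$. The convergence of area and the monotonicity formula show that, given $\varepsilon>0$, the area ratios at all radii below some $t(\varepsilon)$ are at most $1+\varepsilon$ for large $i$.

Suppose $\max|A|\to\infty$, and rescale at a maximum point so that $|A|=1$ there. By the Schauder estimates we obtain, as a $C^2$ limit, a complete nonflat minimal hypersurface in $\R^n$ with area ratios at most $1$. This is impossible by monotonicity. So $|A|$ is bounded, and the Schauder estimates give convergence in $C^2$. The multiplicity is one because the areas converge.
\end{proof}

\begin{proposition}\label{dichotomy}
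Along a subsequence, one of the following holds:
\begin{itemize}
\item[(i)] $\lambda_i^{-1}\Sigma_i$ is a graph over $S^{n-1}$ that tends to $S^{n-1}$ in $C^2$;
\item[(ii)] for some admissible $p_i$, the limit $U$ contains two tangent balls.
\end{itemize}
\end{proposition}

\begin{proof}
We first find admissible points on $\Sigma_i$. Let $L=r_1/\lambda$, so that $D\le CL$ by Proposition \ref{key}. If $L$ is bounded, any points will do. Otherwise assume $L\to\infty$ and put $t=\min\{L,\lambda\}^{1/2}$. On $\Sigma$ the function $|x|$ takes every value between $r_0\le2\lambda$ and $L\lambda$. So there are at least $cL/t$ disjoint balls of radius $t\lambda$ centered on $\Sigma$. One of them has $\mu\le Ct=o(\lambda^{n-2})$, and we let $p_i$ be its center.

The limit $U$ is not empty, since $0\in\partial U$. If (ii) fails, one of its balls has positive distance from all the others. As $\Sigma_i$ is connected, the whole blown down hypersurface converges to the boundary of that ball. Since $\Sigma_i$ encloses the origin, $o$ is finite and $L$ is bounded. Hence $D$ is bounded, Lemma \ref{limit} gives $U=B_1(o)$, and Lemma \ref{smooth} gives (i).
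\end{proof}

\section{Hypersurfaces close to a centered sphere}

We return to the original metric. This section is the Lyapunov--Schmidt reduction of \cite{Ye,EK}, with the integration by parts used in \cite{EK}. We arrange it so that only two derivatives of $h$ have to decay.

Fix $p>n$, write $\|\cdot\|$ for the norm of $W^{2,p}(S^{n-1})$, and let $\Lambda$ be the span of $\theta^1,\dots,\theta^n$. For $|c|\le\lambda/4$ and small $v$, put
\[
\Sigma(c,\lambda,v)=\{c+\lambda(1+v(\theta))\theta:\theta\in S^{n-1}\}.
\]

\begin{proposition}\label{local}
There are $\sigma,\lambda_0>0$ such that, for each $\lambda>\lambda_0$, exactly one hypersurface $\Sigma_\lambda=\Sigma(c,\lambda,v)$ with $|c|\le\lambda/4$, $v\perp\Lambda$ and $\|v\|\le\sigma$ has mean curvature $(n-1)/\lambda$. It satisfies $c=o(\lambda)$ and $\|v\|=O(\lambda^{-q})$. The $\Sigma_\lambda$ form a CMC foliation.
\end{proposition}

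\begin{proof}
Let $\hat h(z)=h(c+\lambda z)$ for $\frac12\le|z|\le2$. Let $\partial_*$ denote any of $\lambda\partial/\partial c^k$ and $\lambda\partial/\partial\lambda$. Then
\[
\|\hat h\|_{C^2}+\|\partial_*\hat h\|_{C^1}\le C\lambda^{-q}.
\]
The mean curvature of $\Sigma(c,\lambda,v)$, multiplied by $\lambda$, is a fixed smooth function of $\theta$ and of
\[
\mathbf j=(v,\nabla v,\nabla^2v),\qquad\mathbf k=(\hat h,\partial\hat h)\big((1+v)\theta\big),
\]
and it is affine in $\nabla^2v$. Its linearization in $v$ at $v=0$, $\hat h=0$ is $-\Delta-(n-1)$. This is an isomorphism from $W^{2,p}\cap\Lambda^\perp$ to $L^p\cap\Lambda^\perp$. By the implicit function theorem, for small $\sigma$ and large $\lambda$ there is a unique $v=v_{c,\lambda}\perp\Lambda$ with $\|v\|\le\sigma$ and $\lambda H-(n-1)\in\Lambda$. It is smooth, it depends smoothly on $(c,\lambda)$, and
\begin{equation}\label{vest}
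\|v\|+\|\partial_*v\|+\sup\big(|\mathbf k|+|\partial_*\mathbf k|\big)\le C\lambda^{-q}.
\end{equation}

For $\Sigma=\Sigma(c,\lambda,v_{c,\lambda})$ define
\[
\Phi(c,\lambda)=2\lambda\int_\Sigma(H_e-H)\,\nu_e\,d\mu_e\in\R^n .
\]
Both $H_e\nu_e$ and $\nu_e$ integrate to zero, $\nu_e$ is close to $\theta$, and $\lambda H-(n-1)\in\Lambda$. Therefore $\Phi(c,\lambda)=0$ if and only if $H=(n-1)/\lambda$.

On the unit sphere, the linearization of mean curvature with respect to the metric reads
\begin{equation}\label{lin}
2(H_e-H)=\Xi(1)\cdot\theta+\dv_{S^{n-1}}(\hat h\theta)^\top+\tr_{S^{n-1}}\hat h+O(|\mathbf k|^2),
\end{equation}
where $\Xi$ is formed from $\hat h$ as in (\ref{flux}). After multiplication by $a\cdot\theta$, with $a$ a unit vector, the linear part becomes
\[
\Xi(a\cdot z)\cdot\theta+\dv_{S^{n-1}}\big((a\cdot\theta)(\hat h\theta)^\top\big).
\]
For general $v$, we subtract from the integrand of $a\cdot\Phi$ the corresponding divergence with $\hat h$ evaluated at $(1+v)\theta$. This does not change the integral, and it gives
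\begin{equation}\label{Phi}
a\cdot\Phi=\int_\Sigma\Xi\big(a\cdot(x-c)\big)\cdot\nu_e\,d\mu_e+\lambda^{n-1}\int_{S^{n-1}}Q(\theta,\mathbf j,\mathbf k).
\end{equation}
Here $\Xi$ is again formed from $h$. The function $Q$ is smooth and affine in $\nabla^2v$, with $Q(\theta,\mathbf j,0)=0$ and $\partial_{\mathbf k}Q(\theta,0,0)=0$. By (\ref{vest}), the derivatives of the last term of (\ref{Phi}) in $c$ and $\lambda$ are $O(\lambda^{n-2-2q})=o(1)$.

Now differentiate the flux in (\ref{Phi}). By (\ref{flux}), the motion of $\Sigma$ contributes the integral of $a\cdot(x-c)\dot R$ times a bounded normal speed. This is $o(1)$, because $\dot R=o(|x|^{-n})$. The dependence of $a\cdot(x-c)$ on $c^k$ contributes
\[
-a^k\int_\Sigma\Xi(1)\cdot\nu_e\,d\mu_e=-\kappa m\,a^k+o(1).
\]
So, as $\lambda\to\infty$ and uniformly for $|c|\le\lambda/4$,
\[
\partial_c\Phi=-\kappa mI+o(1),\qquad\partial_\lambda\Phi=o(1).
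\]
In particular $\Phi(0,\lambda)=o(\lambda)$, and $c\mapsto c+\Phi/(\kappa m)$ is a contraction of $\overline{B_{\lambda/4}}$. Thus $\Phi(\cdot,\lambda)$ has a unique zero $c(\lambda)$, with $c(\lambda)=o(\lambda)$ and $c'(\lambda)=o(1)$. By (\ref{vest}) the family $\Sigma_\lambda$ moves with normal speed $1+o(1)$, so it foliates a neighborhood of infinity.
\end{proof}

\begin{corollary}\label{isleaf}
In case (i) of Proposition \ref{dichotomy}, $\Sigma_i=\Sigma_{\lambda_i}$ for large $i$.
\end{corollary}

\begin{proof}
Moving the center by $\lambda\xi$ changes the graph function by $-\xi\cdot\theta$ to first order. So we can write $\Sigma_i=\Sigma(c_i,\lambda_i,v_i)$ with $v_i\perp\Lambda$, $c_i/\lambda_i\to0$ and $\|v_i\|\to0$.
\end{proof}

\section{Examples}

In this section $r=|x|$ is large and $\gamma$ is the round metric of $S^{n-1}$.

\begin{example}\label{ex1}
\emph{For any $n\ge3$ and $m\ne0$ there is an end of mass $m$, satisfying (\ref{extra}), in which every $N$ occurs in Theorem \ref{structure} with arbitrarily large $r_0$.}

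Choose $f\in C^\infty(S^{n-1})$ with mean value $m$ that vanishes where $|\theta^1|\ge\frac12$. Put
\[
\phi=-f(\theta)r^{2-n},\qquad a=1+r\partial_r\phi=1-(n-2)\phi,\qquad g_0=a^2dr^2+r^2e^{2\phi}\gamma .
\]
This metric is Euclidean in the cone $|x^1|\ge|x|/2$. All principal curvatures of the coordinate spheres are equal to $1/r$. If $R_r$ and $\Delta_r$ are their scalar curvature and Laplacian, the Gauss and Riccati equations give
\[
R=R_r-\frac{n(n-1)}{r^2}+\frac2a\Big(\frac{n-1}{r^2}-\Delta_ra\Big).
\]
Moreover $r^2R_r=(n-1)(n-2)(1-2\phi)-2(n-2)\Delta_\gamma\phi+O_1(r^{4-2n})$. The terms of order zero and one in $\phi$ cancel, so $R=O_1(r^{2-2n})$. Integrating (\ref{lin}) over large coordinate spheres, on which $H=H_e$, shows that the mass is $m$.

Fix $N\ge2$. Consider the Euclidean Delaunay hypersurface \cite{HsY} of mean curvature $n-1$ whose profile $s(x^1)$ solves
\[
s^{n-2}(1+s'^2)^{-1/2}-s^{n-1}=\tau>0
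\]
and has a neck at $x^1=1$. As $\tau\to0$ it converges to the chain of spheres $\partial B_1(2je_1)$, smoothly away from their points of contact. Interpolate its profile with that of $\partial B_1$ over $0.7\le x^1\le0.8$, and with that of $\partial B_1(2(N-1)e_1)$ over $0\le x^1-2(N-1)\le\frac12$. Close it up with these two spheres, and dilate by a large $\lambda$.

The result is an embedded sphere $\Sigma$ with $N$ bubbles, which agrees with $\partial B_\lambda$ outside the flat cone. Its mean curvature $H$ in $g_0$ is $(n-1)/\lambda$ except on the two bands, where the error tends to zero in $C^\infty$ as $\tau\to0$. Choose $\psi$, supported near the bands, with
\[
\psi=0,\qquad\partial_\nu\psi=\frac1\lambda-\frac H{n-1}\qquad\text{on }\Sigma,
\]
and with $\psi\to0$ in $C^\infty$ as $\tau\to0$. In the metric $e^{2\psi}g_0$ the mean curvature of $\Sigma$ is exactly $(n-1)/\lambda$.

Now do this for a sequence $(\lambda_k,N_k)$ with $\lambda_{k+1}>10N_k\lambda_k$, in which every $N\ge2$ appears infinitely often. The modifications lie in disjoint annuli. If $\tau_k\to0$ fast enough, the final metric differs from $g_0$ by $O_3(r^{-2n})$, and it has the stated properties. The $k$-th sphere has area $(N_k+o(1))\,\omega\lambda_k^{n-1}$.
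\end{example}

\begin{example}\label{ex2}
\emph{Theorem \ref{main} fails if $R=o(|x|^{-n})$ is replaced by $0\le R\le C|x|^{-n}$.}

Let $0\le\chi\le1$ be smooth and supported in the intervals $[2^k,2^k(1+k^{-2})]$, $k\ge2$. Suppose $\chi$ equals $1$ on a subinterval of each, and $|\chi'|\le Ck^22^{-k}$ on the $k$-th. Put
\[
\alpha(r)=\exp\Big(n\int_1^r\chi(s)\frac{ds}s\Big),\qquad g=\frac{dr^2}{1-2\alpha r^{2-n}}+r^2\gamma .
\]
The function $\alpha$ increases to a finite limit, which is the mass. We have $h=O_2(r^{-q})$ for every $q<n-2$, and $R=2n(n-1)\chi\alpha r^{-n}$ is integrable. The coordinate spheres form a CMC foliation.

On each shell where $\chi=1$ we have $\alpha=br^n$ for a constant $b$. There $g$ has constant curvature, and the coordinate spheres are concentric geodesic spheres. Move their centers by a $C^1$-small, compactly supported function of the radius. Doing so in every such shell gives a second CMC foliation, which differs from the first outside every compact set.
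\end{example}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{criteria}]
If the theorem fails, there is a sequence $\Sigma_i\ne\Sigma_{\lambda_i}$ with $r_0\to\infty$ that satisfies one of (a), (b), (c). By Proposition \ref{dichotomy} and Corollary \ref{isleaf}, some blow-down limit $U$ contains two balls that are tangent at a point $z$. We work with the blown down hypersurfaces.

(a) The convergence of area measures gives $\liminf|\Sigma_i|\ge2\omega$, a contradiction.

(b) For small $t$ we have $|\partial U\cap B_t(z)|\ge ct^{n-1}$, while the volume of $B_{2t}(z)\setminus U$ is at most $Ct^{n+1}$. By the coarea formula there is $t_i\in[t,2t]$ such that $\partial B_{t_i}(z)$ is transversal to $\Sigma_i$ and $|\partial B_{t_i}(z)\setminus\Omega_i|\le Ct^n+o(1)$. Comparing $\Omega_i$ with $\Omega_i\cup B_{t_i}(z)$, we get
\[
|\Sigma_i\cap B_t(z)|\le Ct^n+o(1).
\]
In the limit $ct^{n-1}\le Ct^n$, which is false for small $t$.

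(c) Each of the two spheres meets the other spheres of $\partial U$ in finitely many points. Points have zero capacity in $S^{n-1}$, since $n-1\ge2$. So there are $\phi_1,\phi_2\in C^\infty_c(\R^n\setminus\{o\})$ with disjoint supports, one for each sphere, such that
\[
\int_{\partial U}|\partial\phi_j|^2<(n-1)\int_{\partial U}\phi_j^2 .
\]
We have $|A|^2\ge n-1$ on $\Sigma_i$, and $\Ric\to0$ on the two supports. Hence for large $i$ the second variation is negative definite on the span of $\phi_1$ and $\phi_2$. This span contains a nonzero function of mean zero, contrary to stability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Existence was proved in Proposition \ref{local}. Let $\mathcal F$ be any CMC foliation. Its leaves are closed hypersurfaces of $\R^n$, so they are two-sided. They have trivial holonomy: a nontrivial increasing germ has an infinite monotone orbit, whereas a compact leaf meets a compact transversal in a finite set. By Reeb's stability theorem, each leaf has a product neighborhood made of leaves.

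Fix $r$ so large that Theorem \ref{criteria} applies and $\mathcal F$ covers $\{|x|\ge r\}$. Finitely many bounded product neighborhoods cover $\partial B_r$, so the leaves that meet $\partial B_r$ lie in a bounded set. Hence the leaf through any point far enough out lies in $\{|x|>r\}$.

Every leaf $\Sigma$ in $\{|x|>r\}$ encloses $B_r$. Otherwise $\overline\Omega$ would be a compact union of leaves. The enclosed volume depends continuously on the leaf, so some leaf in $\overline\Omega$ would enclose the least volume. But the leaf through a point inside that one encloses less.

Thus $\Sigma$ and all the leaves outside it enclose $B_r$, and by (\ref{radii}) they have positive mean curvature. Their outward unit normals form a $C^1$ vector field $\nu$ on $\R^n\setminus\Omega$ with $\dv\nu=H>0$. For a bounded domain $\Omega'\supset\Omega$, the divergence theorem gives
\[
|\partial\Omega'|-|\Sigma|\ge\int_{\Omega'\setminus\Omega}\dv\nu\ge0 .
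\]
So $\Sigma$ is outward minimizing, and $\Sigma=\Sigma_\lambda$ by Theorem \ref{criteria}(b). The two foliations therefore have the same leaf through every point outside a compact set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
It suffices to consider a sequence $\Sigma_i$ with $r_0\to\infty$. By Proposition \ref{key}, $D\to0$. So Lemma \ref{limit} applies to every sequence of base points.

Call $c\in\Omega$ a \emph{center} if $u(c)\le-\lambda/4$ and $c$ minimizes $u$ on $\overline{B_{\lambda/2}(c)}$. In any blow-down, a limit of centers is a negative local minimum point of $u_\infty$, so it is the center of a ball of $U$. Conversely the center of each ball of $U$ is a limit of centers, because it is a strict minimum point of $u_\infty$ on that ball. Choose a maximal family $c_1,\dots,c_N$ of centers with mutual distances at least $\lambda$. In every blow-down these points converge, one to one, to the centers of the balls of $U$.

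Since the base points are arbitrary, it follows that $|c_j-c_k|\ge(2-o(1))\lambda$ for $j\neq k$, and that $\Sigma$ is within Hausdorff distance $o(\lambda)$ of $\bigcup_j\partial B_\lambda(c_j)$. It follows likewise that the part of $\Sigma$ in the Voronoi cell of $c_j$ has area $(\omega+o(1))\lambda^{n-1}$, uniformly in $j$, whether the cell is taken open or closed. Indeed, in the limit the boundary of the cell meets $\partial U$ only at points of tangency. Summing over $j$ gives the area estimate.

Finally take $p_i=0$. By the last assertion of Lemma \ref{limit}, $B_1$ is a ball of $U$. So $r_0/\lambda\to1$, and one of the points, say $c_1$, is $o(\lambda)$. We may replace it by $0$. If $N=1$, then $U=B_1$, and Lemma \ref{smooth} and Corollary \ref{isleaf} give $\Sigma_i=\Sigma_{\lambda_i}$ for large $i$.
\end{proof}

\end{document}
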